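# Bowen's dichotomy for Anosov representations and a dimension characterization of Hitchin components

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a higher-rank version of Bowen's rigidity theorem with no hyperconvexity or conformality assumption. The limit set of a reductive Anosov subgroup of any semisimple Lie group is totally disconnected, is a Lipschitz circle, or has Hausdorff dimension greater than one. We deduce that Hitchin representations are exactly the Zariski dense Borel Anosov surface group representations whose limit set has dimension one. We also classify all Borel Anosov surface group representations into $\mathrm{PSL}_n(\mathbb C)$ with limit set of dimension one. In particular, a quasi-Hitchin representation has this property if and only if it is Hitchin.

## 1. Introduction

Let $G$ be a connected linear real semisimple Lie group and $P$ a proper parabolic subgroup. Let $\rho:\Gamma\to G$ be a $P$-Anosov representation of a hyperbolic group, with limit map $\xi:\partial\Gamma\to G/P$ and limit set $\Lambda=\xi(\partial\Gamma)$. We write $\dim\Lambda$ for its Hausdorff dimension in a Riemannian metric. If $\Gamma$ is not virtually free, then $\partial\Gamma$ contains a circle [BK], so $\dim\Lambda\ge1$. We ask when equality holds.

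Throughout, $S$ is a closed oriented surface of genus at least two. *Borel Anosov* means Anosov for a minimal parabolic subgroup. For $G$ split and adjoint, a *Hitchin* representation is a deformation of a Fuchsian representation into a principal $\mathrm{PSL}_2(\mathbb R)$.

### Previous results

Bowen [B] proved that a quasi-Fuchsian limit set of dimension one is a round circle. More generally, the limit set of a finitely generated Kleinian group is totally disconnected, is a round circle, or has dimension greater than one [BJ]. In higher rank, the strongest results we know of are the following.

* Bridgeman, Pozzetti, Sambarino and Wienhard [BPSW] proved local rigidity near the Hitchin locus in $\mathrm{PSL}_n(\mathbb C)$.
* Farre, Pozzetti and Viaggi [FPV] proved that a *fully hyperconvex* representation $\pi_1S\to\mathrm{PSL}_n(\mathbb C)$ has $\dim\Lambda=1$ exactly when it is real. For $n=3$ they conclude that it is Hitchin.
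* Barman and Gupta [BG] proved entropy rigidity in bending fibres. They recovered the dimension rigidity for hyperconvex representations in the bending fibre of an $n$-Fuchsian representation.
* Yao [Y], answering a question of Li, Pan and Xu [LPX], proved that an irreducible Anosov representation $\pi_1S\to\mathrm{PGL}_3(\mathbb R)$ has projective limit set of dimension one exactly when it is Hitchin.

In each of these settings, $\dim\Lambda$ is known to equal a critical exponent. For general Anosov representations such a formula is open; see [Y, St]. Our method does not need one.

### New results

**Theorem A.** *Let $\rho:\Gamma\to G$ be $P$-Anosov, with $\Gamma$ not virtually free.*

1. *If $\dim\Lambda=1$, then $\Gamma$ is virtually a closed surface group.*
2. *Suppose $\rho(\Gamma)$ has reductive Zariski closure. Then either $\dim\Lambda>1$, or $\Lambda$ is a Lipschitz circle, meaning a circle that is locally a Lipschitz graph in smooth coordinates.*
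3. *Suppose in addition that $G=\mathrm{SL}(V)$, $G/P=\mathbb P(V)$ and $\Lambda$ spans the real vector space $V$. Then $\dim\Lambda=1$ if and only if the series $\sum_\gamma\big(\frac{\sigma_2}{\sigma_1}(\rho(\gamma))\big)^s$ has critical exponent $1$.*

Here $\sigma_i$ are the singular values. "Lipschitz" cannot be improved to "$C^1$", as pairs of distinct Fuchsian representations in $\mathrm{PSL}_2(\mathbb R)^2$ show [PSW].

**Theorem B.** *Suppose $G$ has trivial centre and no compact factors. Let $\rho:\pi_1S\to G$ be Zariski dense and Borel Anosov. Then $\dim\Lambda=1$ if and only if $G$ is split and $\rho$ is Hitchin.*

**Theorem C.** *A Borel Anosov representation $\rho:\pi_1S\to\mathrm{PSL}_n(\mathbb C)$ has $\dim\Lambda=1$ if and only if one of the following holds.*

1. *$\rho$ is conjugate to a Hitchin representation.*
2. *$n$ is odd, $\rho$ preserves a nontrivial splitting $\mathbb C^n=A\oplus B$, and the projective action on each summand of dimension at least two is conjugate to a Hitchin representation.*

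Case 2 occurs for sums of two symmetric powers of a Fuchsian representation with opposite parities. Let $h_k(\rho)$ be the $k$-th root entropy, the critical exponent of $\sum_\gamma\big(\frac{\sigma_{k+1}}{\sigma_k}(\rho(\gamma))\big)^s$.

**Corollary D.** *Let $\rho:\pi_1S\to\mathrm{PSL}_n(\mathbb C)$ be Borel Anosov. Assume any one of the following:*

* *$\rho$ is irreducible, or $n$ is even;*
* *$\rho$ can be deformed to a Hitchin representation through Borel Anosov representations;*
* *$\rho$ lies in the bending fibre of a Hitchin representation, as in [BG].*

*Then either $\rho$ is conjugate to a Hitchin representation, or*
$$\max_k h_k(\rho)\ \ge\ \dim\Lambda\ >\ 1 .$$

The last two assumptions are the two meanings of "quasi-Hitchin" in use. Hitchin representations have $h_k=1$ for all $k$ [PS], so under any of these assumptions that property characterizes them.

### Method

We slice $\Lambda$ by level sets of smooth functions. If a compact invariant family of such functions folds $\Lambda$ everywhere, then a positive measure set of level sets have positive dimension, and so $\dim\Lambda>1$. This step is in the spirit of Przytycki and Urbański's lower bound for Weierstrass-type graphs [PU]. Dimension one therefore forces some functions to be monotone. Complete reducibility turns this into a Lipschitz estimate, and root coordinates turn it into total positivity.

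## 2. Preliminaries

The symbols $\lesssim$ and $\asymp$ denote inequalities up to uniform multiplicative constants.

### The boundary

Put $Z=\partial\Gamma$. The action on $Z$ is minimal, and the pairs $(\gamma^+,\gamma^-)$ of fixed points of infinite-order elements are dense in $Z^2$. Call a nonempty, non-dense open subset of $Z$ a *patch*. For any patches $O,O'$, north–south dynamics gives $\gamma$ with $\gamma O\subset O'$.

**Lemma 1.** *Suppose $O\mapsto W_O$ assigns to each patch a subspace of a finite-dimensional $\Gamma$-module. If the assignment is equivariant, and either preserves or reverses inclusions, then $W_O$ is independent of $O$. In particular it is invariant.*

*Proof.* By the preceding remark, all $W_O$ have the same dimension. Hence nested patches have the same subspace. Any two patches contain smaller patches whose union is a patch. ∎

Fix a visual metric $d\asymp e^{-\varepsilon(\cdot|\cdot)}$ on $Z$ of diameter less than $1/2$. For a ball $B=B(z,r)$ with $r\le1$, write $\tau B=B(z,\tau r)$. Let $\gamma_B$ be the vertex at distance $\lfloor\varepsilon^{-1}\log(1/r)\rfloor$ from the identity on a geodesic ray to $z$. For $w\in B$ and $t\in Z$, hyperbolicity gives
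$$(w|t)_{\gamma_B}=\max\{0,(w|t)-|\gamma_B|\}+O(1).$$
So there is a constant $D$ with
$$D^{-1}\min\{1,d(w,t)/r\}\le d(\gamma_B^{-1}w,\gamma_B^{-1}t)\le D\min\{1,d(w,t)/r\}. \tag{1}$$
Also, $\gamma_B^{-1}B$ stays uniformly away from $\gamma_B^{-1}$ in $\Gamma\cup Z$.

When $Z$ is a circle and $J$ is an arc, put $\gamma_J=\gamma_B$, where $B=B(z,2\operatorname{diam}J)$ for some $z\in J$. By (1), the arcs $\gamma_J^{-1}J$ have diameter bounded below. Thus any sequence of them has a subsequence containing a fixed arc.

### Anosov representations

We use the following standard facts [GW, GGKW, BPS]. Let $\kappa$ be the Cartan projection. A representation is $P$-Anosov exactly when $\alpha(\kappa(\rho(\gamma)))\ge c|\gamma|-C$ for the simple roots $\alpha$ defining $P$. There is a linear representation $V$ of $G$ and an equivariant embedding $G/P\to\mathbb P(V)$ under which $\rho$ becomes projective Anosov.

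A projective Anosov representation has continuous equivariant limit maps $\xi:Z\to\mathbb P(V)$ and $\eta:Z\to\mathbb P(V^*)$ with these properties.

* **(P1)** $\eta(x)$ vanishes on $\xi(t)$ if and only if $t=x$.
* **(P2)** If $\gamma_n\to z$ and $\gamma_n^{-1}\to x$, then every limit of $\rho(\gamma_n)/\|\rho(\gamma_n)\|$ has image $\xi(z)$ and kernel $\ker\eta(x)$.

These properties and the Anosov condition persist on the span of $\Lambda$, since that span lies in no $\ker\eta(x)$. By compactness they imply:

* **(P3)** $|\rho(\gamma)v|\asymp\|\rho(\gamma)\|\,|v|$ for $v\in\xi(t)$, as long as $t$ stays away from $\gamma^{-1}$.

Since $|gv\wedge gv'|\le\sigma_1(g)\sigma_2(g)|v||v'|$, it follows that
$$\operatorname{diam}\xi(B)\lesssim\tfrac{\sigma_2}{\sigma_1}(\rho(\gamma_B)). \tag{2}$$
Covering $Z$ by balls of equal radius gives the known bound of $\dim\Lambda$ by the critical exponent in Theorem A(3); see [PSW]. Applying (2) in all exterior powers gives $\dim\Lambda\le\max_kh_k$ in Corollary D.

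Finally, $\xi^{-1}$ is Hölder. Indeed, take $B=B(s,2d(s,t))$. By (1), the points $\gamma_B^{-1}s$ and $\gamma_B^{-1}t$ are uniformly separated, and hence so are their images under $\xi$. Generators act on $G/P$ by Lipschitz maps, so $1\lesssim C^{|\gamma_B|}d(\xi(s),\xi(t))$, which is the required bound.

## 3. Folding forces dimension greater than one

A *renormalizable family* is a nonempty set $\mathcal F$ of pairs $(x,f)$, with $x\in Z$ and $f:Z\setminus\{x\}\to\mathbb R$ continuous, such that:

* if $(x,f)\in\mathcal F$, then $(\gamma^{-1}x,\,a\,f\circ\gamma+b)\in\mathcal F$ for all $\gamma\in\Gamma$, $a\neq0$ and $b\in\mathbb R$;
* every sequence $(x_n,f_n)$ in $\mathcal F$ has a subsequence along which $x_n\to x$ and $a_nf_n+b_n\to f$ locally uniformly on $Z\setminus\{x\}$, for some $a_n\ne0$, some $b_n$, and some $(x,f)\in\mathcal F$.

A function $f$ *folds* on an open set $O$ if $O$ contains disjoint compact arcs $C_1,C_2$ such that $f(C_1)\cap f(C_2)$ has nonempty interior. On an open arc of a circle, a continuous function that does not fold is weakly monotone.

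**Proposition 2.** *Let $\mathcal F$ be a renormalizable family in which every member folds on every nonempty open subset of its domain. Suppose some $(x,f)\in\mathcal F$ has the form $f=F\circ\xi$, with $F$ smooth near $\xi(Z\setminus\{x\})$. Then $\dim\Lambda>1$.*

*Proof.* Fix a ball $B_*$ whose closure misses $x$. Call a ball *admissible* if it lies in $B_*$ and has radius at most one. Put $\operatorname{osc}B=\operatorname{diam}f(B)$.

**Step 1: uniform estimates.** We claim there is $c\in(0,1/2)$ such that every admissible $B=B(z,r)$ satisfies:

* (a) $\operatorname{osc}B(w,r/4)\ge c\operatorname{osc}B$ for all $w\in\frac12B$;
* (b) $\operatorname{osc}(cB)\le\frac12\operatorname{osc}B$;
* (c) $B$ contains disjoint balls $B^1,B^2$, with radii in $[cr,r/2]$, such that $f(\frac12B^1)\cap f(\frac12B^2)$ contains an interval of length $c\operatorname{osc}B$.

Suppose one of these fails for $B_n=B(z_n,r_n)$ with $c=1/n$. Put $\gamma_n=\gamma_{B_n}$. Along a subsequence, $\gamma_n^{-1}x\to x'$ and $g_n=a_nf\circ\gamma_n+b_n\to g$, with $(x',g)\in\mathcal F$. By (1), the sets $\gamma_n^{-1}B_n$ eventually lie in a fixed compact subset of $Z\setminus\{x'\}$. Thus $|a_n|\operatorname{osc}B_n$ is bounded above.

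Take any $w_n\in\frac12B_n$. Along a further subsequence, the sets $\gamma_n^{-1}B(w_n,r_n/4)$ contain a fixed ball, on which $g$ is nonconstant. So $|a_n|\operatorname{osc}B(w_n,r_n/4)$ is bounded below, and therefore so is $|a_n|\operatorname{osc}B_n$. This rules out the failure of (a). The diameters of $\gamma_n^{-1}B(z_n,r_n/n)$ tend to zero, which rules out the failure of (b).

For (c), choose folding arcs $C_1,C_2$ for $g$ in a fixed ball contained in all the sets $\gamma_n^{-1}(\frac12B_n)$. Choose $0<\tau<1/2$ with $2D\tau<d(C_1,C_2)$. After subdividing the arcs, we may assume their diameters are less than $\tau/(2D)$. Pick $w_i\in C_i$. By (1), the balls $B(\gamma_nw_i,\tau r_n)\subset B_n$ are disjoint, and their halves contain $\gamma_nC_i$. Since arcs are connected, $g_n(C_1)\cap g_n(C_2)$ contains a fixed interval for large $n$. This rules out the failure of (c).

**Step 2: branching over almost every level.** A *state* is a pair $(B,T)$, where $B=B(z,r)$ is admissible and $T\subset f(\frac12B)$ is an interval with $|T|\ge c\operatorname{osc}B$. States exist by (c).

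Given a state and a subinterval $T'\subset T$, choose $w\in\frac12B$ mapping to the midpoint of $T'$. Let $j\ge1$ be the least integer such that $B'=B(w,4^{-j}r)$ has $\operatorname{osc}B'\le|T'|/4$. Then $B'\subset\frac34B$. By (a) and (b),
$$\operatorname{osc}B'\ge c|T'|/4,\qquad j\lesssim1+\log(|T|/|T'|).$$
Applying (c) to $B'$ gives two states $(B^1,T'')$ and $(B^2,T'')$ with disjoint balls inside $\frac34B$. Their common interval $T''$ lies in the middle half of $T'$ and has length at least $c^2|T'|/4$.

In round one, do this with $T'=T$ and remove $T''$. In each later round, do it for every remaining interval. After $m$ rounds, each remaining interval has length at least $4^{-m}|T|$. Their total length is at most $q^m|T|$, where $q=1-c^2/4$.

Thus $T$ is partitioned, up to a null set, into intervals that each carry two child states. A child created in round $m$ has radius between $e^{-Cm}r$ and $r/2$, where $C$ is independent of the state.

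**Step 3: dimension of level sets.** Fix a state $(B_0,T_0)$ and choose $y\in T_0$ uniformly at random. Given $(B_n,T_n)$, take the partition interval containing $y$. Choose one of its two children $(B_{n+1},T_{n+1})$ by an independent fair coin, and let $m_{n+1}$ be its round.

Conditional on the first $n$ steps, $y$ is uniform on $T_n$. So the conditional probability that $m_{n+1}>m$ is at most $q^m$. Hence $\mathbb E\,e^{\theta(m_1+\dots+m_n)}\le C_1^n$ for some $\theta>0$ and $C_1$. By Markov's inequality and Borel–Cantelli, there is a constant $C_2$ such that, almost surely, the radii satisfy $r_n\ge e^{-C_2n}$ for all large $n$.

The balls shrink to a point $p$ with $f(p)=y$. Since $B_{n+1}\subset\frac34B_n$, we have $B(p,r_n/4)\subset B_n$. For fixed $y$, the $2^n$ possible balls $B_n$ are disjoint. So the conditional law $\nu_y$ of $p$ satisfies
$$\nu_y\big(B(p,e^{-C_2n}/4)\big)\le2^{-n}\quad\text{for all large }n,$$
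for almost every $y$ and $\nu_y$-almost every $p$. The mass distribution principle gives $\dim(f^{-1}(y)\cap B_*)\ge(\log2)/C_2$ for almost every $y\in T_0$.

Put $X=\xi(\overline{B_*})$. Since $\xi^{-1}$ is Hölder, there is $s>0$ with $\mathcal H^s(X\cap F^{-1}(y))=\infty$ for almost every $y\in T_0$. The function $F$ is Lipschitz on $X$, so Eilenberg's inequality [M, Theorem 7.7] gives
$$\infty=\int^*\mathcal H^s(X\cap F^{-1}(y))\,dy\lesssim\mathcal H^{1+s}(X).$$
Thus $\dim\Lambda\ge1+s$. ∎

## 4. Proof of Theorem A

By §2, we may assume that $\rho$ is projective Anosov on a real vector space $V$ spanned by $\Lambda$.

**Lemma 3.** *Let $O$ be a patch. Then $\xi(O)$ spans $V$. Moreover, the lines $\xi(a)\wedge\xi(b)$, where $a,b$ lie on a common arc in $O$, span $\bigwedge^2V$.*

*Proof.* The first assertion follows from Lemma 1. By the same lemma, the second span is an invariant subspace $W$ independent of $O$. Put
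$$W_x=\{v\in V:\xi(x)\wedge v\subset W\}.$$
The dimension of $W_x$ is upper semicontinuous and invariant, hence constant by minimality. So $W_x$ depends continuously on $x$.

The set of $x$ with $W_x\not\subset\ker\eta(x)$ is therefore open and invariant. It is nonempty by (P1), because $Z$ contains an arc. Hence it is all of $Z$.

For $\gamma$ of infinite order, choose $v\in W_{\gamma^+}\setminus\ker\eta(\gamma^+)$. The space $W_{\gamma^+}$ is $\gamma$-invariant, and $\rho(\gamma)^{-n}[v]\to\xi(\gamma^-)$ by (P2). Thus $\xi(\gamma^+)\wedge\xi(\gamma^-)\subset W$. Density of fixed-point pairs gives $W=\bigwedge^2V$. ∎

A *pencil* is a pair $(x,\Pi)$, where $\Pi\subset V^*$ is a plane containing $\eta(x)$. A basis $\ell_0,\ell$ of $\Pi$ with $\ell_0\in\eta(x)$ defines a bivector $\omega=\ell_0\wedge\ell$ and a function $f=(\ell/\ell_0)\circ\xi$ on $Z\setminus\{x\}$. Changing the basis changes $f$ by an affine map. For nonzero $v\in\xi(a)$ and $v'\in\xi(b)$,
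$$f(b)-f(a)=\frac{\omega(v\wedge v')}{\ell_0(v)\ell_0(v')}. \tag{3}$$
Using orthonormal bases, we see that every nonempty closed invariant set of pencils defines a renormalizable family.

Assume from now on that $\dim\Lambda=1$.

**Part 1.** By Proposition 2, some pencil function $f$ fails to fold on some patch $O$. By Lemma 3 and (3), every nonempty open subset of $O$ contains an arc on which $f$ is nonconstant. Take such an arc $C\subset O$, and consider the nonempty open set $O'=O\cap f^{-1}(\operatorname{int}f(C))$.

If $O'\setminus C$ were nonempty, it would contain a second such arc, and $f$ would fold. Hence $O'\subset C$, so an open subset of $Z$ is an interval. By minimality, $Z$ is a compact one-manifold. It is a single circle, since every patch embeds in an interval. A hyperbolic group with circle boundary is virtually a closed surface group [Ga, CJ].

**Part 2.** For a patch $O$, let $U_O\subset\bigwedge^2V^*$ be spanned by the bivectors of those pencils with $x\notin O$ that do not fold on $O$. By Lemma 1, $U_O=U$ is independent of $O$ and invariant. Reductivity provides an invariant complement $U'$.

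No pencil has its bivector in $U'$. Otherwise such pencils would form a nonempty closed invariant set whose members fold everywhere, contrary to Proposition 2. In particular $U\ne0$.

Write $g^*$ for pullback by $g$. We claim that
$$\|g^*|_U\|\gtrsim\sigma_1(g)\sigma_2(g)\qquad\text{for } g\in\rho(\Gamma). \tag{4}$$
Suppose this fails along $g_n=\rho(\gamma_n)$, with $\gamma_n^{-1}\to x$. A subsequential limit of $g_n^*/(\sigma_1\sigma_2)$ on $\bigwedge^2V^*$ kills $U$ and preserves $U'$, so its image lies in $U'$. By the singular value decomposition, the image contains $\ell_1\wedge\ell_2$, where $\ell_1,\ell_2$ are limits of the first two right singular covectors of $g_n$. By (P2), $\ell_1\in\eta(x)$. So $U'$ contains the bivector of a pencil, a contradiction.

Now let $I$ be an open arc that is a patch. Choose pencil functions $f_1,\dots,f_m$, nondecreasing on $I$, whose bivectors $\omega_i$ form a basis of $U=U_I$. Their sum is $F\circ\xi$, with $F$ smooth near $\xi(I)$.

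Let $J=[s,t]$ lie in a fixed compact subarc of $I$, and put $g=\rho(\gamma_J)$. Let $v,v'$ range over unit vectors in the lines $\xi(\gamma_J^{-1}J)$. Then
$$\begin{aligned}
F(\xi(t))-F(\xi(s))&\gtrsim\sigma_1(g)^{-2}\max_i\sup_{v,v'}|g^*\omega_i(v\wedge v')|\\
&\gtrsim\sigma_1(g)^{-2}\max_i\|g^*\omega_i\|\\
&\gtrsim\tfrac{\sigma_2}{\sigma_1}(g)\ \gtrsim\ d(\xi(s),\xi(t)).
\end{aligned}\tag{5}$$
The first inequality uses monotonicity, (3) and (P3). The second uses Lemma 3, and its constant is uniform because any sequence of arcs $\gamma_J^{-1}J$ has a subsequence containing a fixed arc. The last two are (4) and (2).

By (5), $dF\ne0$ along the subarc. In smooth coordinates whose first member is $F$, inequality (5) says that $\Lambda$ is locally a Lipschitz graph.

**Part 3.** For each long $\gamma$, choose an arc $J$ of diameter $e^{-\varepsilon|\gamma|}$ with $\gamma_J$ at bounded distance from $\gamma$. For fixed $|\gamma|$, these arcs have bounded overlap. Cover the circle by the interiors of finitely many arcs on which (5) holds. Summing (5) gives
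$$\sum_{|\gamma|=m}\tfrac{\sigma_2}{\sigma_1}(\rho(\gamma))\lesssim1 .$$
The terms decay exponentially in $m$, so the critical exponent is at most one. By §2 it is always at least $\dim\Lambda\ge1$, which gives both implications. ∎

## 5. Root coordinates and the proof of Theorem B

Let $\Gamma=\pi_1S$, and let $\rho:\Gamma\to G$ be Borel Anosov with $\dim\Lambda=1$. We do not yet assume Zariski density.

Fix an Iwasawa decomposition $G=K\exp(\mathfrak a)N$, with minimal parabolic $P=M\exp(\mathfrak a)N$. Let $o^+=P$ and let $o^-$ be the standard opposite flag. The group $N$ acts simply transitively on the flags transverse to $o^+$.

Consider the compact set of $k\in K$ such that $ko^+=\xi(x_k)$ for some $x_k\in Z$. Distinct limit flags are transverse, so for $t\ne x_k$ we can write
$$\xi(t)=k\,u_k(t)\,o^-,\qquad u_k(t)\in N.$$
For a simple restricted root $\alpha$, let $\chi_\alpha:N\to\mathfrak g_\alpha$ be the $\mathfrak g_\alpha$-component of the logarithm. This is a homomorphism. Put $\zeta^\alpha_k=\chi_\alpha\circ u_k$. For $\mathrm{PSL}_n(\mathbb C)$ these are the tangent projections of [FPV], which we do not assume to be injective.

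Given $\gamma$, write $k^{-1}\rho(\gamma)=n\,e^{-H}k'^{-1}$ with $n\in N$, $H\in\mathfrak a$ and $k'\in K$. Then $x_{k'}=\gamma^{-1}x_k$, and
$$u_k(\gamma t)=n\,e^{-H}u_{k'}(t)e^{H},\qquad \zeta^\alpha_k\circ\gamma=\chi_\alpha(n)+e^{-\alpha(H)}\zeta^\alpha_{k'}. \tag{6}$$

Below, $J=[s,t]$ ranges over subarcs of a fixed compact arc missing $x_k$, and $H_J$ is the value of $H$ for $\gamma=\gamma_J$. Applying (P3) in the fundamental proximal representations of $G$ gives
$$H_J=\kappa(\rho(\gamma_J)^{-1})+O(1). \tag{7}$$

**Lemma 4.** *For each simple root $\alpha$, either every $\zeta_k^\alpha$ is constant, or every $\zeta_k^\alpha$ is a strictly monotone map into a real affine line. In the second case,*
$$|\zeta_k^\alpha(t)-\zeta_k^\alpha(s)|\asymp e^{-\alpha(H_J)}. \tag{8}$$

In the second case we call $\alpha$ *active* for $\rho$.

*Proof.* We drop the superscript $\alpha$. Consider either of these properties of a map defined on an arc:

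* its image lies in an affine subspace of dimension at most a given integer;
* it is a weakly monotone map into a line.

If one $\zeta_k$ has such a property on one open arc, then every $\zeta_k$ has it on its whole domain. Indeed, apply (6) to the powers of an element whose attracting point lies in that arc. A limit gives some $\zeta_{k'}$ with the property on its whole domain. The set of such $k'$ is closed and right $M$-invariant, and its image in $Z$ is $\Gamma$-invariant. Minimality proves the claim.

It follows that the direction space $E_k$ of the affine span of $\zeta_k(J)$ has dimension independent of $k$ and $J$. So $E_k$ is independent of $J$ and continuous in $k$. Suppose this dimension is positive. The functions $\ell\circ\zeta_k+b$, with $\ell$ linear and nonzero on $E_k$, form a renormalizable family. By Proposition 2, some $f=\ell\circ\zeta_k$ is monotone on an arc $I$.

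In (6) we have $E_{k'}=E_k$. By compactness, the images of $\gamma_J^{-1}J$ under $\zeta_{k'}$ and under $\ell\circ\zeta_{k'}$ have diameters bounded above and below. Thus
$$\operatorname{diam}\zeta_k(J)\asymp e^{-\alpha(H_J)}\asymp\operatorname{diam}f(J). \tag{9}$$
The first comparison holds for every $k$.

By (9), $f$ is strictly monotone on $I$ and $\zeta_k\circ f^{-1}$ is locally Lipschitz. Choose $t_0\in I$ such that this map has a derivative $v$ at $f(t_0)$. Then
$$\zeta_k(t)=\zeta_k(t_0)+(f(t)-f(t_0))v+o(|f(t)-f(t_0)|).$$
Apply (6) to arcs $J\ni t_0$ shrinking to $t_0$. By (9), the rescaled error tends to zero. In the limit we obtain a map $\zeta_{k_\infty}$ that is weakly monotone into a line on some arc.

Hence every $\zeta_k$ is weakly monotone into a line. Monotonicity is strict because $\zeta_k$ is constant on no arc. Now (9) gives (8). ∎

**Lemma 5.** *Let $\rho,\rho'$ be Borel Anosov representations of $\Gamma$, possibly into different groups, whose limit sets have dimension one. If $\alpha$ is active for $\rho$ and $\beta$ is active for $\rho'$, then $\alpha(\kappa(\rho(\gamma)))-\beta(\kappa(\rho'(\gamma)))$ does not tend to $+\infty$ as $|\gamma|\to\infty$.*

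*Proof.* Suppose it does. By (7) and (8), the increments of $\zeta^\alpha$ on short arcs are uniformly $o(1)$ times those of $\zeta'^{\,\beta}$. The latter has finite variation on a compact arc. Summing over finer and finer partitions shows that $\zeta^\alpha$ is constant there, a contradiction. ∎

We use two results on positivity in a split adjoint group. Choose nonzero simple root vectors $X_\alpha$, and let $N_{\ge0}$ be the semigroup generated by the elements $\exp(tX_\alpha)$ with $t\ge0$.

* **Lusztig** [L, §§2, 4]. The semigroup $N_{\ge0}$ is closed. Its totally positive part $N_{>0}$ consists of those $u\in N_{\ge0}$ for which $uo^-$ is transverse to $o^-$.
* **Fock–Goncharov** [FG, Theorem 1.15]. A representation of $\pi_1S$ is Hitchin if and only if it admits a continuous equivariant *positive* map from $Z$ to the flag variety.

Here positive means that each cyclically ordered tuple is sent, up to the group action and the choice of the $X_\alpha$, to a tuple $(o^+,o^-,u_1o^-,u_1u_2o^-,\dots)$ with all $u_i\in N_{>0}$.

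*Proof of Theorem B.* Suppose $\dim\Lambda=1$. Since $\rho$ is Zariski dense, $\Lambda$ is Zariski dense in $G/P$. So the image of $\zeta_k^\alpha$ affinely spans $\mathfrak g_\alpha$. By Lemma 4, every simple root is active and $\dim\mathfrak g_\alpha=1$.

The Lie algebra of $M$ acts skew-symmetrically, hence trivially, on the lines $\mathfrak g_{\pm\alpha}$. These lines generate $\mathfrak g$, because there are no compact factors. So $M$ is finite and $G$ is split.

Fix $k$, and choose $X_\alpha$ so that $\zeta_k^\alpha=\varphi_\alpha X_\alpha$ with $\varphi_\alpha$ increasing. For $J=[s,t]$, put $\Delta_\alpha=\varphi_\alpha(t)-\varphi_\alpha(s)$ and $\Delta=\sum_\alpha\Delta_\alpha$. By (6),
$$u_k(s)^{-1}u_k(t)=e^{-H_J}u'e^{H_J}$$
with $u'$ in a fixed compact subset of $N$. By (8), the components of its logarithm along non-simple roots are $O(\Delta^2)$. So in a faithful matrix representation,
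$$u_k(s)^{-1}u_k(t)=\prod_\alpha\exp(\Delta_\alpha X_\alpha)+O(\Delta^2).$$

Multiply these identities over a partition of a given arc $[s,t]$. The sum of the $\Delta$'s is fixed, while the sum of their squares tends to zero with the mesh. Since $N_{\ge0}$ is closed, $u_k(s)^{-1}u_k(t)\in N_{\ge0}$. Transversality of $\xi(s)$ and $\xi(t)$ places this element in $N_{>0}$. As $k$ was arbitrary, $\xi$ is positive and $\rho$ is Hitchin.

Conversely, suppose $\rho$ is Hitchin. Then $u_k(s)^{-1}u_k(t)$ is a product of elements $\exp(t_iX_{\alpha_i})$ with $t_i\ge0$. Applying the homomorphisms $\chi_\alpha$ gives $\sum t_i=\Delta$. In a left-invariant metric on $N$, we therefore have $d(u_k(s),u_k(t))\lesssim\Delta$. Since $\Delta$ is additive over partitions, $\xi$ is rectifiable and $\dim\Lambda=1$. ∎

## 6. Proofs of Theorem C and Corollary D

In both cases listed in Theorem C, the limit curve is rectifiable by the last paragraph of §5. In case 2, this is because it is a smooth image of the pair of limit curves of the summands.

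Conversely, let $\rho:\Gamma=\pi_1S\to\mathrm{PSL}_n(\mathbb C)$ be Borel Anosov with $\dim\Lambda=1$. All Zariski closures below are real. For subgroups of $\mathrm{PSL}_n(\mathbb C)$, we take closures of their preimages in $\mathrm{SL}_n(\mathbb C)$.

### Step 1: semisimplification

Choose a composition series $(W_i)$ for $\rho$, and let $\rho^{ss}$ be the action on the associated graded space. It is Borel Anosov [GGKW].

The numbers $\dim(\xi^k(x)\cap W_i)$ are upper semicontinuous and invariant, hence constant. So the graded flag of $\xi(x)$ is a smooth function of $\xi(x)$ on a submanifold containing $\Lambda$. It is the limit flag of $\rho^{ss}$, as one checks at attracting fixed points. Thus the limit set of $\rho^{ss}$ also has dimension one.

We also have
$$\kappa(\rho(\gamma))=\kappa(\rho^{ss}(\gamma))+O(1). \tag{10}$$
To see this, consider a sequence with $\gamma_m\to z$ and $\gamma_m^{-1}\to x$. After multiplying by a fixed element, we may assume $z\ne x$. By (P1) and (P2), norms are then comparable to spectral radii in every exterior power, for both representations. Since $\rho$ and $\rho^{ss}$ have the same eigenvalues, (10) follows.

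### Step 2: the Zariski closure of $\rho^{ss}$

Let $L$ be the identity component, as a Lie group, of the Zariski closure of $\rho^{ss}(\Gamma)$. Let $\Gamma_0$ be the corresponding finite-index normal subgroup. The group $L$ is reductive. Choose a Hermitian norm for which it is self-adjoint, and a Cartan subspace $\mathfrak a_L$.

For $\gamma\in\Gamma_0$, the singular values of $\rho^{ss}(\gamma)$ are the numbers $e^{\mu(\kappa_L(\gamma))}$, where $\mu$ runs over the weights of $\mathfrak a_L$ and $\kappa_L(\gamma)$ is the Cartan projection in $L$. The Borel Anosov condition implies that the weight spaces are complex lines. It also implies that $|(\mu-\mu')(\kappa_L(\gamma))|$ grows linearly in $|\gamma|$ for distinct weights.

Since $\Gamma_0$ is one-ended and $\kappa_L$ is coarsely Lipschitz, each such difference has constant sign outside a finite set. We can therefore order the weights so that
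$$(\mu_i-\mu_j)(\kappa_L(\gamma))\ge c|\gamma|-C\qquad\text{for } i<j. \tag{11}$$

Each positive root of $L$ is such a difference. So the flag $F_0$ defined by the ordered weight lines is fixed by the minimal parabolic $P_L$. The stabilizer of $F_0$ in $L$ is solvable and contains $P_L$, hence equals $P_L$. In particular, $\bar L=L/Z(L)$ has no compact factors, and $L/P_L$ embeds smoothly in the flag variety.

By (11), the induced representation $\bar\rho:\Gamma_0\to\bar L$ is Borel Anosov. It is Zariski dense, and the embedding identifies its limit set with that of $\rho^{ss}$. By Theorem B and its proof, $\bar L$ is split, $\bar\rho$ is Hitchin, and all its simple roots are active.

### Step 3: the irreducible summands

If $\mu-\alpha$ and $\mu-\beta$ were both weights, for distinct simple roots $\alpha$ and $\beta$, then (11) would contradict Lemma 5. Each irreducible $L$-summand of $\mathbb C^n$ is generated from its highest weight line by simple lowering operators. So its weights form a single chain, each obtained from the previous one by subtracting a simple root.

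It follows that a principal $\mathfrak{sl}_2(\mathbb R)$ of $L$ acts irreducibly on each summand. Irreducible modules of a split semisimple algebra have real forms. Hence $\Gamma_0$ acts projectively on each summand of dimension at least two by a conjugate of a Hitchin representation.

Colour each position $i\in\{1,\dots,n\}$ by the summand containing the weight $\mu_i$. The resulting word is a palindrome, since inverting an element reverses the order of its eigenvalues.

Call $[i,j]$ a *link* if $i<j$ are successive positions of one colour. Then $\mu_i-\mu_j$ is a simple root of $L$. By (11) and Lemma 5, no link properly contains another.

Keep any two colours and delete the rest. Every interior run of the remaining palindrome has length one, since otherwise two links would be nested. So the word has the form
$$A^m\,BAB\cdots AB\,A^m\qquad(m\ge1), \tag{12}$$
where the alternating middle part may be a single $B$. This word has odd length. Thus any two summands have dimensions of opposite parity, and there are at most two summands.

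The group $\Gamma$ normalizes $L$, and the summands have different dimensions, so $\Gamma$ preserves each of them. On a summand of dimension at least two, it preserves the positive limit curve of $\Gamma_0$. That curve contains a real projective frame, so $\Gamma$ acts by real projective maps. By Fock–Goncharov, this action is Hitchin.

If there is one summand, then $\rho=\rho^{ss}$ and we are in case 1. If there are two, then $n$ is odd, and it remains to show that $\rho$ is semisimple.

### Step 4: the extension splits

Suppose positions $k$ and $k+1$ have different colours. By (12), $[k,k+1]$ is properly contained in a link. Apply Lemma 5 to $\bar\rho$ and $\rho|_{\Gamma_0}$, using (10) and (11). It shows that the $k$-th simple root of $\mathrm{PSL}_n(\mathbb C)$ is inactive for $\rho$.

Choose $1\ne\gamma_0\in\Gamma_0$ and an eigenbasis $e_1,\dots,e_n$ of $\rho(\gamma_0)$, ordered by decreasing modulus. Use this basis to define $K$, $N$ and $o^\pm=\xi(\gamma_0^\pm)$. The basis vectors of one colour span the invariant subspace $W=W_1$. The others span a complement $W'$, and we identify $\rho^{ss}$ with the block diagonal part of $\rho$.

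Since $\rho^{ss}(\gamma_0)=\rho(\gamma_0)$, we may conjugate $\mathfrak a_L$ within $L$ so that $e_i$ has weight $\mu_i$. Take a principal $\mathfrak{sl}_2$ with dominant neutral element $h\in\mathfrak a_L$. On a summand of dimension $p$, its eigenvalues are $p-1,p-3,\dots,1-p$. By (12), the diagonal entries of $h$ strictly decrease. So if $i,j$ have different colours, the matrix unit $E_{ij}$ has odd $h$-weight, and that weight is one only when $j=i+1$.

Let $Q$ be the Zariski closure of $\rho(\Gamma)$, and put
$$R=\{Y\in\operatorname{Hom}(W',W):1+Y\in Q\}.$$
This is a real subspace invariant under $L$. The group $1+R$ is the kernel of the block diagonal projection on $Q$. If $R=0$, then $Q$ is reductive and $\rho$ is semisimple.

Otherwise $R$ is a nonzero $\mathfrak{sl}_2$-module with odd weights. It therefore contains a nonzero vector of weight one,
$$Y=\sum_k y_kE_{k,k+1},$$
where $k$ runs over the colour changes. The Zariski closure of $\Lambda$ is $Q$-invariant, so it contains $(1+Y)o^-$.

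For each colour change $k$, inactivity says that the regular function $uo^-\mapsto u_{k,k+1}$ is constant on $\Lambda\setminus\{o^+\}$. It vanishes at $o^-$, so it also vanishes at $(1+Y)o^-$. Thus $Y=0$, a contradiction. This proves Theorem C. ∎

### Proof of Corollary D

By Theorem C and §2, it suffices to exclude case 2. This is immediate if $\rho$ is irreducible or $n$ is even.

Suppose $\rho$ lies in a bending fibre. By the definition of a pleated representation [BG, §2.3], the limit flags at the vertices of a plaque are in general position. Such a triple has trivial stabilizer in $\mathrm{PSL}_n(\mathbb C)$. In case 2, however, scaling one summand fixes every limit flag.

For the deformation assumption, consider the complex line bundles
$$\mathcal L_k=\operatorname{Hom}(\xi^{k+1}/\xi^k,\ \xi^k/\xi^{k-1})$$
on $T^1S$, where $\xi$ is evaluated at the forward endpoint. Their isomorphism classes are constant under Borel Anosov deformations.

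Let $\mathcal T$ be the tautological real line bundle of a Fuchsian representation into $\mathrm{SL}_2(\mathbb R)$. For a Hitchin representation, deformation to the Fuchsian locus gives $\mathcal L_k\cong\mathcal T^{2}\otimes\mathbb C$, which is trivial.

In case 2, write $\rho=[\rho_A\oplus\chi\rho_B]$, where $\rho_A,\rho_B$ are lifted Hitchin or trivial representations and $\chi:\Gamma\to\mathbb C^*$ is a character. Deform the two blocks separately to symmetric powers of Fuchsian representations, and deform the twisting character to $1$. At a colour change this gives $\mathcal L_k\cong\mathcal T\otimes\mathbb C$, because the two dimensions have opposite parity.

The class $w_1(\mathcal T)$ is nonzero on the circle fibre of $T^1S$, which is a torsion class in $H_1(T^1S;\mathbb Z)$. So $w_1(\mathcal T)$ has no integral lift, and its Bockstein $c_1(\mathcal T\otimes\mathbb C)$ is nonzero. Hence a representation in case 2 cannot be deformed to a Hitchin representation through Borel Anosov representations. ∎
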